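\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ha}{\mathcal H}
\newcommand{\En}{\mathscr E}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\mres}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Concentration of min-max $p$-harmonic maps on stationary varifolds of arbitrary codimension}
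\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $M$ be a closed Riemannian manifold of dimension $n+m$, and let $N$ be a closed manifold with $\pi_{n-1}(N)\neq0$, for instance $\Sp^{n-1}$. We show that, as $p\to n^-$ along a set of logarithmic density one, the rescaled energy of suitable min-max $p$-harmonic maps from $M$ to $N$ concentrates entirely on a nonzero stationary rectifiable varifold of codimension $n$. The density of this varifold is a finite sum of energies of $n$-harmonic $(n-1)$-spheres in $N$.

The proof rests on a sharp bound for the distribution of $|\nabla u|$ under the energy measure of a stationary map, and on the analysis of its equality case.
\end{abstract}

\tableofcontents

\section{Introduction}

Throughout the paper $n\geq2$ and $m\geq1$ are integers, $M$ is a closed connected Riemannian manifold of dimension $d=n+m$, and $N\subset\R^\ell$ is a closed connected submanifold. We are interested in the limit, as $p\to n^-$, of the measures
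\begin{equation}\label{eq:mu}
\mu_p:=(n-p)|\nabla u_p|^p\vol
\end{equation}
when the maps $u_p\colon M\to N$ are critical points of the $p$-energy.

Caselli, Freguglia and Picenni \cite{CFP} proved that, for $\Sp^{n-1}$-valued maps on Euclidean domains, the rescaled $p$-energy $\Gamma$-converges to a multiple of the area in codimension $n$. This describes the behavior of minimizers. To find minimal varieties in a general closed manifold one needs saddle points, an application pointed out in \cite[Remark~1.3]{CFP}, and $\Gamma$-convergence does not control them. For circle-valued maps in codimension two, their concentration on a stationary rectifiable varifold is a theorem of Stern \cite{SternCircle}. We know of no corresponding result for $n\geq3$.

Theorem~\ref{thm:minmax} gives such a result in every dimension and codimension, and for general targets, outside a sparse set of exponents. It also identifies the density of the limit. We derive it from Theorem~\ref{thm:main}, which is a sharp inequality for stationary maps together with a description of the sequences that saturate it.

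\subsection{Main results}

Fix a smooth function $W\colon\R^\ell\to[0,\infty)$ that vanishes exactly on $N$, equals $\dist(y,N)^2$ near $N$, and equals $|y|$ for large $|y|$. Given $k\geq1$ and a continuous map $\Psi_0\colon\Sp^{k-1}\to C^1(M;N)$, we define the min-max value by penalization, as in \cite{SternCircle,SternPass}:
\begin{equation}\label{eq:c}
c(p):=\sup_{\Lambda>0}\ \inf_\Psi\ \max_{\xi\in\overline B{}^k}\int_M|\nabla\Psi(\xi)|^p+\Lambda W(\Psi(\xi)).
\end{equation}
Here $\Psi\colon\overline B{}^k\to W^{1,p}(M;\R^\ell)$ ranges over the continuous extensions of $\Psi_0$. We also set
\[
\En:=\Big\{\int_{\Sp^{n-1}}|\nabla\phi|^n:\ \phi\in W^{1,n}(\Sp^{n-1};N)\text{ is nonconstant and weakly $n$-harmonic}\Big\}.
\]
A set $\mathcal P\subset(n-1,n)$ has \emph{logarithmic density one} if $\{-\log(n-p):p\in\mathcal P\}$ has density one at $+\infty$.

\begin{teo}\label{thm:minmax}
Assume that
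\begin{equation}\label{eq:growth}
0<\liminf_{p\to n^-}\,(n-p)c(p)\leq\limsup_{p\to n^-}\,(n-p)c(p)<\infty.
\end{equation}
Then there are a set $\mathcal P$ of logarithmic density one and stationary $p$-harmonic maps $u_p\colon M\to N$, $p\in\mathcal P$, with $\int_M|\nabla u_p|^p=c(p)$ and the following property. Every sequence $p\to n^-$ in $\mathcal P$ has a subsequence along which $\mu_p\rightharpoonup\|V\|$, where $V$ is a nonzero stationary rectifiable $m$-varifold. At $\|V\|$-almost every point, the density of $V$ is a finite sum of elements of $\En$.

Moreover, \eqref{eq:growth} holds on every $M$ if $k=n$ and $\Psi_0(\xi)$ is the constant map $\alpha(\xi)$, where $\alpha\colon\Sp^{n-1}\to N$ is any smooth map that is not null-homotopic.
\end{teo}

For the second result, we call a map $u\in W^{1,p}(M;N)$ \emph{$K$-regular} if it satisfies the usual small energy estimate with constant $K$. This means that, for $x\in M$ and $r\leq1/K$,
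\begin{equation}\label{eq:reg}
r^{p-d}\int_{B_r(x)}|\nabla u|^p\leq\frac1K\quad\Longrightarrow\quad|\nabla u|\leq\frac Kr\ \text{ a.e.\ in }B_{r/2}(x).
\end{equation}

\begin{teo}\label{thm:main}
Let $K,E>0$. We consider $K$-regular stationary $p$-harmonic maps $u\colon M\to N$ with $p<n$ and $(n-p)\int_M|\nabla u|^p\leq E$.
\begin{itemize}
\item[$(i)$] (Sharp tail estimate) For every $\kappa\in(0,1)$ there is $p_0<n$ such that, if $p>p_0$, each of these maps satisfies
\begin{equation}\label{eq:tail}
\int_{\{|\nabla u|>\lambda\}}|\nabla u|^p\leq(1+\kappa)\,\lambda^{-(1-\kappa)(n-p)}\int_M|\nabla u|^p\qquad\text{for all }\lambda\geq1,
\end{equation}
and therefore
\begin{equation}\label{eq:entropy}
(n-p)\int_M|\nabla u|^p\log|\nabla u|\leq\frac{1+\kappa}{1-\kappa}\int_M|\nabla u|^p.
\end{equation}
\end{itemize}
Now let $u_j$ be a sequence of such maps, with $p_j\to n^-$, whose measures \eqref{eq:mu} satisfy $\mu_j\rightharpoonup\mu_\infty$.
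\begin{itemize}
\item[$(ii)$] (Rectifiability) For every $\lambda>1$, each weak limit of $\mu_j\mres\{|\nabla u_j|^{n-p_j}>\lambda\}$ is an $m$-rectifiable measure.
\item[$(iii)$] (Equality case) Suppose that
\begin{equation}\label{eq:equality}
(n-p_j)^2\int_M|\nabla u_j|^{p_j}\log|\nabla u_j|-(n-p_j)\int_M|\nabla u_j|^{p_j}\to0.
\end{equation}
Then $\mu_\infty=\|V\|$ for a stationary rectifiable $m$-varifold $V$, whose density is almost everywhere a finite sum of elements of $\En$.
\end{itemize}
\end{teo}

The set $\En$ is bounded away from zero (Lemma~\ref{lem:E}), so Allard's regularity theorem \cite{Allard72} applies to $V$. When $n=2$, the elements of $\En$ are the squared lengths of the nonconstant closed geodesics of $N$, divided by $2\pi$. This gives the following.

\begin{cor}
Let $N=\Sp^{n-1}$ and let $\alpha$ be the identity. Then, on every $M$, the varifolds $V$ of Theorem~\ref{thm:minmax} are smooth minimal submanifolds of codimension $n$ on a dense open subset of their support. If $n=2$, then $V/2\pi$ is an integral varifold.
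\end{cor}

\begin{rem}
The standard vortex $x'/|x'|$ gives asymptotic equality in \eqref{eq:tail} and \eqref{eq:entropy}. Some condition like \eqref{eq:equality} is needed in $(iii)$. Indeed, on a flat torus, maps that wind quickly around a closed geodesic of $N$ give a multiple of the volume measure in the limit.
\end{rem}

\begin{rem}
We prove that the maps of Theorem~\ref{thm:minmax} are $K$-regular, for every target and with $K$ independent of $p$. For round spheres and homogeneous targets, an estimate of the form \eqref{eq:reg} is known for all stationary maps \cite{TW}. We do not use this fact.
\end{rem}

\begin{rem}
Two questions are not settled here. We do not know whether the exceptional exponents can be removed from Theorem~\ref{thm:minmax}. Also, for $N=\Sp^{n-1}$ and $n\geq3$ we do not prove that $V$ is a multiple of an integral varifold. That would follow if the only maps $\phi$ contributing to the density were isometries.
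\end{rem}

\subsection{Motivation and related works}

\subsubsection{The phase transition and gauge-theoretic frameworks}

Almgren \cite{Almgren} constructed stationary integral varifolds of every dimension by min-max in spaces of cycles. Constructions through elliptic equations are available in codimension one, by the Allen--Cahn equation \cite{HT,Guaraco}, and in codimension two, by the abelian Higgs model \cite{PSHiggs}. For the Ginzburg--Landau equation the concentrated part of the energy is a stationary rectifiable varifold \cite{BBO,SternGL}, which need not be integral \cite{PSquant}. For minimizers with a general vacuum manifold, see \cite{CFW}. In codimension three, the $\mathrm{SU}(2)$ Yang--Mills--Higgs energy $\Gamma$-converges to the area \cite{PPS}, and solutions can be built near nondegenerate minimal submanifolds \cite{Badran}. The behavior of general critical points is posed as a question in \cite{PPS}.

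\subsubsection{The \texorpdfstring{$p$}{p}-energy framework}

For minimizers as $p\to n^-$ we refer to \cite{HLW,CFP} and the references there. Stern \cite{SternCircle} treats all stationary circle-valued maps as $p\to2^-$, with no assumption like \eqref{eq:equality}, and obtains integrality when $d=2$. His proof uses the Hodge decomposition of the one-form $u^*d\theta$, and does not extend to higher codimension.

In \cite{SternPass} he constructs stationary $p$-harmonic maps with energy of order $1/(n-p)$ for every $n$. They are mountain passes between two maps that are $(n-2)$-homotopic but act differently on real cohomology in degree $n-1$, with $M$ and $N$ oriented. This is a case of \eqref{eq:growth} with $k=1$, so Theorem~\ref{thm:minmax} applies to it.

For fixed noninteger $p$, strong compactness is due to Toro and Wang \cite{TW} and, for penalized energies, to Wang \cite{Wang}. Higher integrability is studied in \cite{NVV}. The new feature of \eqref{eq:tail} is that its constant tends to the sharp value $1$ while the energy diverges.

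\subsubsection{The strategy and its sources}

Put $\ep=n-p$. To a point $x$ we attach a lifetime $\sigma(x)$, such that $u$ is regular near $x$ below the scale $e^{-\sigma(x)/\ep}$. For the standard vortex, $\sigma$ has the exponential distribution of rate one under the energy measure. We show that the rate is always at least one. The reason is a Pohozaev identity, which forces a concentrated sheet to leave a fraction $\ep$ of its energy at each logarithmic scale.

Since there are $1/\ep$ scales, this identity must be localized with error $o(\ep)$. The standard bound for the squared distance from a plane by the density drop, as in \cite{NV}, is not precise enough. We improve it by means of an identity for the barycenter of the energy, which is linear in the density drop.

The left-hand side of \eqref{eq:equality} is the derivative of the rescaled energy with respect to $-\log(n-p)$. Struwe's monotonicity trick \cite{Struwe} and \eqref{eq:entropy} then give \eqref{eq:equality} for most $p$. Entropy conditions obtained by differentiating in the exponent were used in \cite{Lamm} for the Sacks--Uhlenbeck energy.

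We also borrow generalized varifolds from \cite{AS}, the comparison with spherical means from \cite{SU}, the slicing argument from \cite{Allard86,Lin}, the small energy argument from \cite{Schoen,CS,Wang}, and the ball construction from \cite{Jerrard,Sandier}. The formula for the density is analogous to the energy identity for harmonic maps \cite{LR,NVidentity}, with cones in place of bubbles.

\subsection{Organization of the paper}

Section~\ref{sec:def} collects the identities that follow from stationarity. Section~\ref{sec:flat} contains the flatness estimate. Parts $(i)$ and $(ii)$ of Theorem~\ref{thm:main} are proved in Section~\ref{sec:tail}, and part $(iii)$ in Section~\ref{sec:equality}. Section~\ref{sec:minmax} deals with Theorem~\ref{thm:minmax}. Two lemmas based on known techniques are proved in Section~\ref{sec:app}.

\section{Definitions and notation}\label{sec:def}

We identify a linear subspace $P\subset\R^d$ with the orthogonal projection onto it. When an $m$-plane $P$ is fixed, we write $y=(y',y'')\in P^\perp\times P$ and $\nu=y'/|y'|$, and we denote by $\tr_PS$ the trace of a symmetric form $S$ on $P$.

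\subsection{Stationary maps and stationary pairs}

A \emph{stationary pair} with exponent $p$ consists of a Radon measure $\mu$ and a field of nonnegative symmetric forms $S$, with $\tr S\leq p$, such that
\begin{equation}\label{eq:stat}
\int(\dv X-S:\nabla X)\,d\mu=0\qquad\text{for every vector field }X\in C^1_c.
\end{equation}
Convergence of pairs means weak convergence of both $\mu$ and $S\mu$.

A map $u\in W^{1,p}(M;N)$ is \emph{weakly $p$-harmonic} if $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$ is normal to $N$. In that case $|\Delta_pu|\leq C|\nabla u|^p$. The map is \emph{stationary} if, in addition, \eqref{eq:stat} holds for $\mu=|\nabla u|^p\vol$ and $S=p\,du^Tdu/|\nabla u|^2$. For this pair $\tr S=p$.

\begin{lemma}\label{lem:E}
The set $\En$ is closed, and $e_0:=\inf\En>0$.
\end{lemma}

\begin{proof}
The $n$-energy on $\Sp^{n-1}$ controls a H\"older seminorm. If the energy of $\phi$ is small, then so is its oscillation, and testing the equation with $\phi-\fint\phi$ shows that $\phi$ is constant. A sequence $\phi_i$ with bounded energy subconverges uniformly to some $\phi$. Testing with $\phi_i-\phi$ shows that the convergence is strong in $W^{1,n}$.
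\end{proof}

\subsection{Density ratios}

Let $\varphi(v)=c_m(1-|v|^2)_+^4$, normalized to have integral one on $\R^m$, and define $\psi\geq0$ by $\nabla\varphi=-\psi v$. Note that $\psi^2\leq C\varphi$. For a stationary pair in $\R^d$ we put
\[
\theta(x,r):=r^{p-d}\int\varphi\Big(\frac{y-x}r\Big)d\mu(y),\qquad
\mathbf b(x,r):=r^{p-d}\int\varphi\Big(\frac{y-x}r\Big)(y-x)\,d\mu(y).
\]

\begin{lemma}\label{lem:mono}
With $v=(y-x)/r$, we have
\begin{equation}\label{eq:mono}
r\,\partial_r\theta(x,r)=r^{p-d}\int\big[\varphi(v)(p-\tr S)+\psi(v)S(v,v)\big]\,d\mu(y).
\end{equation}
If $\tr S=p$, then for $0<\rho<r$
\begin{equation}\label{eq:bary}
|\mathbf b(x,r)|\leq r\big(\theta(x,r)-\theta(x,\rho)\big)+\rho\,\theta(x,\rho).
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{eq:stat} with $\varphi(v)v$ gives \eqref{eq:mono}. Now assume that $\tr S=p$. The field $\varphi(v)v$ is the gradient of a compactly supported function. Testing with this function times a constant vector gives $\int\varphi(v)(v-Sv)\,d\mu=0$. If we test with $v_i\varphi(v)v$, the terms in which $v_i$ is differentiated therefore cancel, and we obtain
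\[
\partial_r\mathbf b(x,r)=r^{p-d}\int v\,\psi(v)S(v,v)\,d\mu.
\]
Hence $|\partial_r\mathbf b|\leq r\,\partial_r\theta$. We integrate from $\rho$ to $r$ and use $|\mathbf b(x,\rho)|\leq\rho\,\theta(x,\rho)$.
\end{proof}

On $M$ we define $\theta(x,r)$, for $r\leq r_0(M)$, with the geodesic distance and an additional factor $e^{C_Mr}$. As usual, for suitable $C_M$ this makes $\theta$ nondecreasing in $r$.

\begin{lemma}\label{lem:rigid}
Consider a stationary pair in $\R^d$ with exponent $p<d$. Assume that $\theta(0,\cdot)\equiv1$ and that $\theta(y,\cdot)$ is constant for $\mu$-a.e.\ $y\in B_1$. Then $p$ is an integer. If $p=n$, then $\mu=\Ha^m\mres P$ and $S=P^\perp$ for some $m$-plane $P$.
\end{lemma}

\begin{proof}
Let $y\in B_1$ be a point where $\theta(y,\cdot)$ is constant. By \eqref{eq:mono}, $S(z)z=0$ and $S(z)(z-y)=0$ for $\mu$-a.e.\ $z$. Thus $Sy=0$, and \eqref{eq:stat} shows that $\mu$ is invariant in the direction $y$.

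Let $P$ be the span of all these points. Then $\mu$ is invariant under $P$ and $\mu(B_1\setminus P)=0$. The identity $\theta(0,r)=1$ gives $\dim P=d-p$ when used for $r<1$, and $\mu(\R^d\setminus P)=0$ when used for $r>1$. Finally, test \eqref{eq:stat} with $\zeta(z)\langle z,e\rangle e'$, where $e\in P^\perp$. This gives $S(e,e')=\langle e,e'\rangle$.
\end{proof}

We need two more general facts. For every finite measure $\mu$ on $M$, every $f\geq0$ and every $\rho\leq r_0$,
\begin{equation}\label{eq:avg}
\int\Big(\fint_{B_\rho(x)}f\,d\mu\Big)d\mu(x)\leq C\int f\,d\mu.
\end{equation}
Indeed, covering $B_\rho(y)$ by $C$ sets of diameter less than $\rho$ gives $\int_{B_\rho(y)}\mu(B_\rho(x))^{-1}d\mu(x)\leq C$. The second fact is Allard's strong constancy lemma.

\begin{lemma}[\cite{Allard86}; see also \cite{DDG}]\label{lem:constancy}
Let $f_j\geq0$ be bounded in $L^1(\R^m)$, and suppose that $\nabla f_j=\dv Y_j+w_j$, with all these functions supported in a fixed ball. If $\|Y_j\|_{L^1}\to0$ and $\sup_j\|w_j\|_{L^1}<\infty$, then $\{f_j\}$ is precompact in $L^1$.
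\end{lemma}

\section{Quantitative flatness at typical scales}\label{sec:flat}

In Sections~\ref{sec:flat}--\ref{sec:equality}, $u$ is a map as in Theorem~\ref{thm:main}, the number $\ep=n-p$ is small, and $\mu=\ep|\nabla u|^p\vol$. The constants $c,C$ depend only on $n,M,N,K,E$. By monotonicity, $\theta\leq C$. We set
\[
r_s:=r_0e^{-s/\ep},\qquad\sigma(x):=\sup\{s\geq0:\theta(x,r_s)\geq\ep^2\},\qquad\Phi(s):=\mu(\{\sigma\geq s\}),
\]
with $\sup\varnothing=0$. If $\theta(y,r)<\ep^2$, then \eqref{eq:reg} gives $|\nabla u|\leq C/r$ in $B_{cr}(y)$, and hence $\theta(y,\ep^2r)<\ep^3$. In particular,
\begin{equation}\label{eq:life}
\ep\log^+|\nabla u|\leq\sigma+C\ep\quad\text{a.e.}
\end{equation}

Fix $\beta\in(0,1)$, take any $s_1\geq2\beta$, and put
\[
I:=[s_1,s_1+2],\qquad\Phi_0:=\Phi(s_1-\beta),\qquad\A:=\{(x,s)\in M\times I:\sigma(x)\geq s\}.
\]
Let $\bar\mu$ be the product of $\mu$ and Lebesgue measure on $M\times I$, so that $\bar\mu(\A)\leq2\Phi_0$. We write $o(1)$ for quantities that tend to zero with $\ep$ when the other parameters are fixed, uniformly in $u$, in $s_1$ and in the points involved.

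The function $g(y,r):=\log\max\{\theta(y,r),\ep^3\}$ is nondecreasing in $r$ and has oscillation at most $C|\log\ep|$. It is constant for $r\leq r_{s_1}/\ep$ unless $\sigma(y)\geq s_1-\beta$. Therefore, for $0<\lambda_1<\lambda_2\leq1/\ep$,
\begin{equation}\label{eq:drop}
\int\big[g(y,\lambda_2r_s)-g(y,\lambda_1r_s)\big]\,d\bar\mu(y,s)\leq C\Phi_0\,\ep|\log\ep|\log\frac{\lambda_2}{\lambda_1}.
\end{equation}

We now set
\[
\gamma:=\frac1{20d},\quad\delta:=\ep^{1-\gamma},\quad R:=\ep^{-\gamma},\quad\tau:=\ep^{3\gamma},\quad D(y,s):=g(y,r_s/\ep)-g(y,\ep r_s).
\]
We call $(x,s)\in\A$ \emph{good} if
\[
D(x,s)\leq\delta\qquad\text{and}\qquad\fint_{B_\rho(x)}D(\cdot,s)\,d\mu\leq\delta\quad\text{for }\rho=3r_s\text{ and }\rho=Rr_s.
\]
By \eqref{eq:drop} and \eqref{eq:avg}, the set $\G$ of good points satisfies
\begin{equation}\label{eq:bad}
\bar\mu(\A\setminus\G)\leq C\Phi_0\,\ep^\gamma|\log\ep|^2=o(1)\Phi_0.
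\end{equation}

At a good point $(x,s)$ we use normal coordinates centered at $x$, with $r_s$ as the unit of length. We denote by $\tilde\mu$ the measure $r_s^{p-d}\mu/\theta(x,r_s)$ in these coordinates and by $\tilde\theta$ its density ratios, and we write $D(y)$ for $D(y,s)$. Since $r_s\leq r_0e^{-2\beta/\ep}$, the rescaled metric on $B_{2/\ep}$ is closer to the Euclidean one, in $C^1$, than any power of $\ep$. We therefore compute as in $\R^d$. The resulting errors are absorbed in all the estimates below.

From $D(0)\leq\delta$ and $\theta(x,r_s)\geq\ep^2$ we get $\tilde\theta(0,\rho)=1+O(\delta)$ for $\ep\leq\rho\leq1/\ep$. It follows that, for $y\in B_R$ and $\ep\leq\rho_1\leq\rho_2\leq1/(4\ep)$,
\begin{equation}\label{eq:pinch}
\tilde\theta(y,\rho_2)\leq C,\qquad\tilde\theta(y,\rho_2)-\tilde\theta(y,\rho_1)\leq C(D(y)+\ep).
\end{equation}

\begin{prop}\label{prop:flat}
At every good point there is an $m$-plane $P$ with the following properties.
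\begin{itemize}
\item[$(a)$] $\displaystyle\int_{B_1}\min\{|y'|,\tau\}^2\,d\tilde\mu\leq C\ep^{1+\gamma}$ \ and \ $\tilde\mu(B_3\cap\{|y'|>\tau/2\})\leq C\ep^{1-5\gamma}$.
\item[$(b)$] If $y\in B_2$ and $|y'|>t$, with $t\in[\tau,1]$, then $\tilde\theta(y,t/2)\leq\ep^{3/4}$ and $\tilde\theta(y,6)\geq c$.
\item[$(c)$] The pair $(\tilde\mu,S)$ is $o(1)$-close to $(\Ha^m\mres P,P^\perp)$ in the weak topology on $\R^d$.
\end{itemize}
\end{prop}

\begin{proof}
The main point is to find $P$ such that
\begin{equation}\label{eq:height}
|y'|\leq CR\,(D(y)+\delta)+C\sqrt\delta/R\qquad\text{for all }y\in B_3.
\end{equation}
To do so we rescale once more, so that $R$ becomes the unit of length and the density ratios are preserved.

By \eqref{eq:pinch} and goodness, every limit of these pairs as $\ep\to0$ satisfies the assumptions of Lemma~\ref{lem:rigid}. Thus $\bar S:=\int_{B_2}S\,d\tilde\mu$ is close to a fixed multiple of a projection of rank $n$. Let $Q$ be the spectral projection of $\bar S$ for its $n$ largest eigenvalues. For $y\in B_1$, integrating \eqref{eq:mono} between the radii $4$ and $5$ gives
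\[
\int_{B_2}S(z-y,z-y)\,d\tilde\mu(z)\leq C(D(y)+\ep).
\]
Combining this with the same bound for $y=0$, we find $c|Qy|^2\leq\bar S(y,y)\leq C(D(y)+\delta)$. Hence
\begin{equation}\label{eq:rough}
\int_{B_1}|Qy|^2\,d\tilde\mu\leq C\delta.
\end{equation}

For $y\in B_{1/8}$ define
\[
F(y):=\frac{\int\varphi(2(z-y))\,Qz\,d\tilde\mu(z)}{\int\varphi(2(z-y))\,d\tilde\mu(z)}.
\]
The denominator is at least $c$ and is bounded in $C^2$. So \eqref{eq:rough} gives $\|F\|_{C^2(B_{1/8})}\leq C\sqrt\delta$. On the other hand, $F(y)-Qy=Q\mathbf b(y,1/2)/\tilde\theta(y,1/2)$. By \eqref{eq:bary} with $\rho=\ep$, and by \eqref{eq:pinch},
\[
|F(y)-Qy|\leq C(D(y)+\ep).
\]
In particular $|F(0)|\leq C\delta$, and Taylor's formula yields
\[
|(Q-\nabla F(0))y|\leq C(D(y)+\delta)+C\sqrt\delta\,|y|^2\qquad\text{for }y\in B_{1/8}.
\]
The linear map $Q-\nabla F(0)$ takes values in the range of $Q$ and is $C\sqrt\delta$-close to $Q$. Its kernel $P$ is therefore an $m$-plane, and the left-hand side is at least $|y'|/2$. Scaling back gives \eqref{eq:height}. Note that $P$ depends measurably on $(x,s)$.

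By \eqref{eq:height}, $\min\{|y'|,\tau\}^2\leq C\tau R(D(y)+\delta)+C\delta/R^2$. Moreover, $|y'|>\tau/2$ implies $D(y)\geq c\tau/R$. Since $\int_{B_3}D\,d\tilde\mu\leq C\delta$, we obtain $(a)$.

In $(b)$, the ball $B_{t/2}(y)$ lies in $B_3\cap\{|y'|>\tau/2\}$. Hence $\tilde\theta(y,t/2)\leq C\tau^{-d}\ep^{1-5\gamma}\leq\ep^{3/4}$, because $(3d+5)\gamma<1/4$. The other bound follows from $B_1\subset B_3(y)$. Finally, $(c)$ follows from Lemma~\ref{lem:rigid} by compactness, and $(a)$ identifies the plane.
\end{proof}

At a good point, and for $t\in[\tau,1/2]$, we define
\[
A_t:=\frac1\ep\,\tilde\mu(B_2\cap\{|y'|>t\}),\qquad H_t:=\frac1\ep\int_{B_1}\min\{|y'|,t\}^2\,d\tilde\mu.
\]

\begin{lemma}\label{lem:AH}
We have
\[
\int_\G A_t\,d\bar\mu\leq C\Phi_0|\log t|,\qquad\int_\G H_t\,d\bar\mu\leq C\Phi_0\big(t^2|\log t|+\ep^\gamma\big).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:flat}$(b)$, each point $y$ counted in $A_t$ satisfies $g(y,6r_s)-g(y,tr_s/2)\geq|\log\ep|/2$. Thus
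\[
A_t\leq\frac C{\ep|\log\ep|}\fint_{B_{2r_s}(x)}\big[g(y,6r_s)-g(y,tr_s/2)\big]\,d\mu(y),
\]
and the first bound follows from \eqref{eq:avg} and \eqref{eq:drop}. For the second, write $H_t\leq H_\tau+\int_\tau^t2\rho A_\rho\,d\rho$ and use Proposition~\ref{prop:flat}$(a)$.
\end{proof}

\begin{lemma}\label{lem:poho}
Let $h\in(\tau,1/2]$. Let $\chi=\chi(|y'|)$ be Lipschitz and nonincreasing, equal to $1$ on $[0,\tau]$ and to $0$ on $[h,\infty)$. Then at every good point
\begin{equation}\label{eq:poho}
1+\frac1{2\ep}\int\varphi\chi\tr_PS\,d\tilde\mu\leq\frac1\ep\int\varphi\,|y'||\chi'|\,\big(1-S(\nu,\nu)\big)\,d\tilde\mu+CH_h+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Since $\tr S=p$, every field of the form $X=\zeta y'$ satisfies
\begin{equation}\label{eq:radial}
\dv X-S:\nabla X=\zeta(\ep+\tr_PS)+y'\cdot\nabla\zeta-S(y',\nabla\zeta).
\end{equation}
We use \eqref{eq:stat} with $\zeta=\varphi\chi$. The terms containing $\nabla\varphi$ are bounded in absolute value by
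\[
C\psi\chi\big(|y'|^2+|y'|\sqrt{\tr_PS}\big)\leq\tfrac12\varphi\chi\tr_PS+C\chi|y'|^2\mathbf 1_{B_1}.
\]
It remains to note that $\int\varphi\chi\,d\tilde\mu=1+o(1)$, by Proposition~\ref{prop:flat}$(a)$.
\end{proof}

\section{The sharp tail estimate}\label{sec:tail}

The energy that leaves a sheet could concentrate again on sheets of much smaller density. The next lemma shows that such sheets are short-lived. Here we need the $p$-harmonic map equation, in addition to stationarity.

\begin{lemma}\label{lem:low}
For every $\kappa>0$ there is $\theta_0>0$ such that, for small $\ep$,
\[
\bar\mu\big(\{(x,s)\in\A:\theta(x,r_s)\leq\theta_0\}\big)\leq\kappa\Phi_0.
\]
\end{lemma}

\begin{proof}
We choose $A$ large, then $h$ small, and then $\theta_0$ small. Put $L=|\log h|$. By \eqref{eq:bad} and Lemma~\ref{lem:AH}, all points of $\A$ outside a set of measure $\kappa\Phi_0$ are good and satisfy
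\[
A_{h^5}\leq AL,\qquad H_h\leq h.
\]
Suppose that $\theta(x,r_s)\leq\theta_0$ at such a point, and write $u$ in the rescaled coordinates.

The $p$-energy of $u$ in $B_2\cap\{|y'|>h^5\}$ is $\theta(x,r_s)A_{h^5}\leq\theta_0AL$. If $\theta_0$ is small, \eqref{eq:reg} gives $|\nabla u|\leq C/|y'|$ on $B_{|y'|/4}(y)$ for every $y$ in
\[
U:=B_1\cap\{h^4<|y'|<h\}.
\]
Let $\bar u$ be the mean of $u$ on the $(n-1)$-spheres where $y''$ and $|y'|$ are constant, and let $\nabla_\omega$ be the gradient along these spheres. A Lipschitz map with small energy has small oscillation. After decreasing $\theta_0$, we thus have $|u-\bar u|\leq1/L$ in $U$.

Let $\zeta=\varphi\chi_1(|y'|)$, where $\chi_1$ equals $1$ on $[h^3,h^2]$, vanishes outside $[h^4,h]$, and is affine in $\log|y'|$ on the two remaining intervals. Then $|y'||\nabla\zeta|\leq C/L$. We test the equation with $\zeta(u-\bar u)$. Using $|\Delta_pu|\leq C|\nabla u|^p$ and the Poincar\'e inequality on the spheres, we get
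\[
\int\zeta|\nabla u|^{p-2}\nabla u:(\nabla u-\nabla\bar u)\leq\frac CL\int_U|\nabla u|^p.
\]
By convexity, and then by Jensen's inequality on the spheres, $p$ times the left-hand side is at least
\[
\int\zeta\big(|\nabla u|^p-|\nabla\bar u|^p\big)\geq\int\zeta\big(|\nabla u|^p-(|\nabla u|^2-|\nabla_\omega u|^2)^{p/2}\big)\geq\frac12\int\zeta|\nabla u|^{p-2}|\nabla_\omega u|^2.
\]
If $S_\omega$ denotes the trace of $S$ in the spherical directions, this shows that
\begin{equation}\label{eq:angular}
\frac1\ep\int\zeta S_\omega\,d\tilde\mu\leq\frac CLA_{h^5}\leq CA.
\end{equation}

Now apply \eqref{eq:poho} with $\chi=\chi_0^2$, where $\chi_0$ decreases from $1$ to $0$ on $[h^3,h^2]$ and is affine in $\log|y'|$ there. On this interval,
\[
|y'||\chi'|=\frac{2\chi_0}L\leq\frac\chi2+\frac2{L^2},\qquad1-S(\nu,\nu)\leq\tr_PS+S_\omega.
\]
The term $\chi\tr_PS/2$ is absorbed by the left-hand side of \eqref{eq:poho}. By \eqref{eq:angular}, we are left with $1\leq CA/L+Ch+o(1)$. This is false for small $h$.
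\end{proof}

Given $0<h\leq1/30$ and $0<t\leq h^2$, from now on we write $L:=\log(h/t)$ and $T:=\{t<|y'|<h\}$. We let $\chi$ be the cutoff that decreases from $1$ to $0$ on $[t,h]$ and is affine in $\log|y'|$ there. At a good point, \eqref{eq:poho} reads
\begin{equation}\label{eq:poho2}
1+Z\leq\frac1{\ep L}\int_T\varphi\,d\tilde\mu+CH_h+o(1),
\end{equation}
where
\[
Z:=\frac1{2\ep}\int\varphi\chi\tr_PS\,d\tilde\mu+\frac1{\ep L}\int_T\varphi\,S(\nu,\nu)\,d\tilde\mu\geq0.
\]
The following is an approximate form of the inequality $\Phi'\leq-\Phi$, with $Z$ as a remainder.

\begin{prop}\label{prop:rate}
There are $h$ and $t$ as above, depending on $\beta$, such that the following holds for small $\ep$. For every $s_2\in[s_1,s_1+1]$ there is a set $\G'\subset\G\cap\{s\leq s_2\}$ with $\bar\mu((\A\cap\{s\leq s_2\})\setminus\G')\leq\beta\Phi_0$ and
\begin{equation}\label{eq:rate}
\int_{s_1}^{s_2}\Phi(s)\,ds+\int_{\G'}Z\,d\bar\mu\leq(1+\beta)\Phi(s_1-\beta)-\Phi(s_2+\beta).
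\end{equation}
\end{prop}

\begin{proof}
Let $\theta_0$ be given by Lemma~\ref{lem:low} with $\kappa=\beta^2/20$. Let $\G'$ be the set of good points with $s\leq s_2$ and $\theta(x,r_s)>\theta_0$. Then
\begin{equation}\label{eq:G'}
\int_{s_1}^{s_2}\Phi\,ds=\bar\mu(\A\cap\{s\leq s_2\})\leq\bar\mu(\G')+(\kappa+o(1))\Phi_0.
\end{equation}

We integrate \eqref{eq:poho2} over $\G'$, and estimate the main term by Fubini's theorem. Let $(x,s)\in\G'$, and let $y\in B_{r_s}(x)$ lie in the corresponding set $T$. Put $\theta_1=c\theta_0\leq\theta_0$. By Proposition~\ref{prop:flat}$(b)$ and the bound $\theta\leq C$,
\[
\theta(y,tr_s/2)<\theta_1\leq\theta(y,6r_s).
\]
For fixed $y$, this confines $s$ to an interval of length $\ep\log(12/t)$. It also shows that $y$ belongs to
\[
Y:=\{y:\theta(y,tr_{s_2}/2)<\theta_1\leq\theta(y,6r_{s_1})\}.
\]

Next, at a good point and for $y\in B_1$, we have $\tilde\theta(y,1)\leq\tilde\theta(y,R)\leq\tilde\theta(0,R)+C/R=1+o(1)$. In other words, $\theta(y,r_s)\leq(1+o(1))\theta(x,r_s)$. For fixed $y$ and $s$ it follows that
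\[
\int_{\{x:(x,s)\in\G\}}\frac{r_s^{p-d}\varphi(\dist(x,y)/r_s)}{\theta(x,r_s)}\,d\mu(x)\leq1+o(1).
\]
Together with Lemma~\ref{lem:AH}, these facts give
\begin{equation}\label{eq:fub}
\int_{\G'}(1+Z)\,d\bar\mu\leq(1+o(1))\frac{\log(12/t)}{\log(h/t)}\,\mu(Y)+\big(Ch^2|\log h|+o(1)\big)\Phi_0.
\end{equation}

Every $y\in Y$ has $\sigma(y)\geq s_1-\beta$. If in addition $\sigma(y)\geq s_2+\beta$, then $\ep^2\leq\theta(y,r_s)\leq\theta_0$ for all $s\in[s_2+\beta/2,s_2+\beta]$. By Lemma~\ref{lem:low}, the points of this second kind have measure at most $2\kappa\Phi_0/\beta$. Therefore
\[
\mu(Y)\leq\Phi_0-\Phi(s_2+\beta)+\beta\Phi_0/10.
\]
Choose $h$ so that $Ch^2|\log h|\leq\beta/10$, and then $t$ so that the quotient of logarithms in \eqref{eq:fub} is at most $1+\beta/10$. Now \eqref{eq:rate} follows from \eqref{eq:G'} and \eqref{eq:fub}.
\end{proof}

\begin{proof}[Proof of $(i)$ and $(ii)$ in Theorem~\ref{thm:main}]
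For $s\geq\beta$, apply \eqref{eq:rate} with $s_1=s+\beta$ and $s_2=s_1+\sqrt\beta$. Since $\Phi$ is nonincreasing,
\[
\Phi(s+\sqrt\beta+2\beta)\leq\frac{1+\beta}{1+\sqrt\beta}\,\Phi(s).
\]
The smallness required of $\ep$ does not depend on $s$, so we can iterate. Given $\kappa$, taking $\beta$ small and then $\ep$ small, we obtain
\begin{equation}\label{eq:Phi}
\Phi(s)\leq(1+\kappa)e^{-(1-\kappa)s}\mu(M)\qquad\text{for all }s\geq0.
\end{equation}
Using this with $\kappa/2$ in place of $\kappa$, we deduce \eqref{eq:tail} from \eqref{eq:life}. Integrating \eqref{eq:tail} against $d\lambda/\lambda$ gives \eqref{eq:entropy}.

We turn to $(ii)$. Along a subsequence, $(\mu_j,S_j)$ converges to a stationary pair $(\mu_\infty,S_\infty)$ with $\tr S_\infty=n$. By monotonicity, the $m$-density $\Theta$ of $\mu_\infty$ exists and is finite everywhere. Moreover,
\begin{equation}\label{eq:usc}
\Theta(x)\geq\limsup_j\theta_j(x_j,\rho_j)\qquad\text{whenever }x_j\to x\text{ and }\rho_j\to0.
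\end{equation}
A measure with positive finite $m$-density almost everywhere is $m$-rectifiable \cite{Preiss}. So $\mu_\infty\mres\{\Theta>0\}$ is $m$-rectifiable.

Let $s_1=\min\{1,\frac13\log\lambda\}$. By \eqref{eq:life}, for large $j$ we have $\sigma\geq2s_1$ where $|\nabla u_j|^{\ep_j}>\lambda$. By Lemma~\ref{lem:low}, the part of this set where $\theta_j(\cdot,r_{s_1})\leq\theta_0$ has measure at most $\kappa E/s_1$. By \eqref{eq:usc}, the rest accumulates only on $\{\Theta\geq\theta_0\}$. As $\kappa$ is arbitrary, each limit measure in $(ii)$ is bounded by $\mu_\infty\mres\{\Theta>0\}$.
\end{proof}

\section{The equality case}\label{sec:equality}

We first show that, where the remainder $Z$ is small, the density ratio is close to the energy of a cone.

\begin{lemma}\label{lem:cone}
For all $A,\kappa>0$ there is $z_0>0$ with the following property. Let $h,t$ be fixed as in \eqref{eq:poho2}, and let $\ep$ be small enough. If a good point satisfies $Z\leq z_0$ and $H_t\leq ALt^2$, then $\dist(\theta(x,r_s),\En\cup\{0\})\leq\kappa$.
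\end{lemma}

\begin{proof}
For $w\in P\cap B_{1/4}$ and $\rho\in[t,\sqrt{th}/2]$, consider the cylinder and the shell
\[
\mathcal C=\{|y''-w|<\rho,\ |y'|<2\rho\},\qquad\mathcal C'=\mathcal C\cap\{|y'|>\rho\}.
\]
On $\mathcal C$ we have $\varphi\geq c$ and $\chi\geq1/2$. Average over $w$ and $\log\rho$. By Fubini's theorem, the means of
\[
\frac1{\ep\rho^m}\Big(\int_{\mathcal C}\tr_PS\,d\tilde\mu+\int_{\mathcal C'}S(\nu,\nu)\,d\tilde\mu\Big)\qquad\text{and}\qquad\frac1{\ep\rho^{m+2}}\int_{\mathcal C}|y'|^2\,d\tilde\mu
\]
are at most $CZ$ and $CH_t/(Lt^2)$, respectively. We fix a cylinder for which the two quantities are at most $Cz_0$ and $CA$.

Suppose that the lemma is false. Take counterexamples with $z_0\to0$, in which $\ep_j$ is as small as we wish in terms of $t_j$. We may assume that their density ratios converge to some $e\notin\En\cup\{0\}$. Rescale the chosen cylinders to $\mathcal C=B^n_2\times B^m_1$. By Proposition~\ref{prop:flat}$(c)$, the rescaled maps $v_j$ satisfy
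\begin{gather}
\ep_j|\nabla v_j|^{p_j}dy\rightharpoonup e\,\Ha^m\mres P,\qquad\int_{\mathcal C}|y'|^2|\nabla v_j|^{p_j}\leq CA,\label{eq:cyl1}\\
\int_{\mathcal C}|\nabla v_j|^{p_j}\tr_PS_j+\int_{\mathcal C'}|\nabla v_j|^{p_j}S_j(\nu,\nu)\to0.\label{eq:cyl2}
\end{gather}

On $\mathcal C'$, the measures $|\nabla v_j|^{p_j}dy$ subconverge to a finite measure $\omega$. Let $\zeta\in C^1_c(\mathcal C')$. We test \eqref{eq:stat} with $\zeta\xi$ for $\xi\in P$, and with $\zeta y'$. By \eqref{eq:radial} and \eqref{eq:cyl2}, we get $\int\partial_\xi\zeta\,d\omega=\int y'\cdot\nabla\zeta\,d\omega=0$. So $\omega$ is the product of $dy''$, of $d|y'|/|y'|$ and of a finite measure on $\Sp^{n-1}$. In particular, balls of radius $r$ have measure $O(r^{m+1})$, and \eqref{eq:reg} shows that the maps $v_j$ are locally uniformly Lipschitz in $\mathcal C'$.

Let $v$ be a locally uniform limit. Testing the equation with $\zeta(v_j-v)$ shows that $\nabla v_j\to\nabla v$ locally in measure. Hence $v$ is weakly $n$-harmonic, and $v=\phi(y'/|y'|)$ by \eqref{eq:cyl2}. It follows that $\phi\colon\Sp^{n-1}\to N$ is weakly $n$-harmonic.

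Finally, we use \eqref{eq:radial} with $\zeta=\zeta_1(y'')\zeta_2(|y'|)$. Here $\zeta_1\in C^1_c(B^m_1)$ has integral one, and $\zeta_2$ decreases from $1$ to $0$ within a compact subinterval of $(1,2)$. The terms containing $S_j$ tend to zero, by \eqref{eq:cyl1}, \eqref{eq:cyl2} and the Cauchy--Schwarz inequality. What remains is
\[
e=-\int\zeta_1\,|y'|\,\zeta_2'\,|\nabla v|^n\,dy=\int_{\Sp^{n-1}}|\nabla\phi|^n,
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of $(iii)$ in Theorem~\ref{thm:main}]
\emph{Step 1: the structure at an intermediate scale.} By \eqref{eq:life} and \eqref{eq:equality},
\[
\int_0^\infty\Phi_j\,ds=\int\sigma\,d\mu_j\geq\mu_\infty(M)-o(1).
\]
Together with \eqref{eq:Phi} and the monotonicity of $\Phi_j$, this gives $\Phi_j(s)\to\mu_\infty(M)e^{-s}$ for every $s>0$.

Fix $s_1\in(0,1)$ and take $s_2=2s_1$. Then \eqref{eq:rate} shows that $\limsup_j\int_{\G'}Z\,d\bar\mu_j\leq C\beta$. Since $|\log t|\leq2L$, Lemma~\ref{lem:AH} shows that $H_t\leq ALt^2$ outside a set of measure $C/A+o(1)$. We apply Lemma~\ref{lem:cone}, and let $j\to\infty$, then $\beta\to0$, and then $A\to\infty$. The conclusion is that $\dist(\theta_j(x,r_s),\En\cup\{0\})\to0$ in $\bar\mu_j$-measure on $\A\cap\{s\leq2s_1\}$. By Lemma~\ref{lem:low}, the same holds with $\En$ in place of $\En\cup\{0\}$.

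We now let $s_1$ tend to zero slowly with $j$, and select a suitable $s\in[s_1,2s_1]$. This produces radii $\rho_j\to0$ with $\rho_j^{\ep_j}\to1$, and sets $G_j$ with $\mu_j(M\setminus G_j)\to0$. By Proposition~\ref{prop:flat}$(c)$ and Lemma~\ref{lem:E}, we can arrange the following.
\begin{itemize}
\item[$(*)$] If $x_j\in G_j$, the pairs $(\rho_j^{-m}\mu_j,S_j)$, dilated by $1/\rho_j$ around $x_j$, subconverge in $\R^d$ to $(e\,\Ha^m\mres P',(P')^\perp)$, for some $e\in\En$ and some $m$-plane $P'$.
\end{itemize}

\emph{Step 2: the limit varifold.} Every point of $\supp\mu_\infty$ is a limit of points of $G_j$. By \eqref{eq:usc}, $\Theta\geq e_0$ on $\supp\mu_\infty$, and so $\mu_\infty$ is $m$-rectifiable. We identify $S_\infty$ as in \cite{AS}.

Let $x_0$ be a Lebesgue point of $S_\infty$ at which $\mu_\infty$ has an approximate tangent plane $P$. Blowing up \eqref{eq:stat} at $x_0$ shows that the symmetric matrix $\mathrm{Id}-S_\infty(x_0)$ vanishes on $P^\perp$. This matrix has trace $m$ and eigenvalues at most $1$, so it equals $P$. Thus \eqref{eq:stat} says that the rectifiable varifold $V$ with weight $\mu_\infty$ is stationary.

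\emph{Step 3: the density.} Let $x_0$ be as above. We dilate around $x_0$ by factors that diverge slowly with $j$, and keep the same notation. We may then assume that the metrics converge to the Euclidean one, that $\rho_j\to0$, that $(*)$ holds, and that
\[
\mu_j\rightharpoonup\Theta(x_0)\Ha^m\mres P,\qquad\mu_j(B_3\setminus G_j)+\int_{B_3}\tr_PS_j\,d\mu_j\to0.
\]
By \eqref{eq:avg}, after removing from $G_j$ a set of vanishing measure, $\fint_{B_{\rho_j}(x)}\tr_PS_j\,d\mu_j\to0$ uniformly for $x\in G_j\cap B_2$. For these points we then have $P'=P$ in $(*)$.

Take $0\leq\zeta\in C^\infty_c(B_2)$ with $\zeta=1$ on $B_1$, and let $f_j$ be the density of the projection of $\zeta\mu_j$ onto $P$. We test \eqref{eq:stat} with the fields $\zeta X(y'')$, where $X$ takes values in $P$. Since $|S_jP|\leq C\sqrt{\tr_PS_j}$, the functions $f_j$ satisfy the assumptions of Lemma~\ref{lem:constancy}. Hence $f_j\to\Theta(x_0)\zeta$ in $L^1(P)$, and the same is true of their averages on balls of radius $\rho_j$.

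Put $G_j'=G_j\cap B_{1/2}$. By averaging, we can choose $w_j\in P\cap B_{1/8}$ so that the slabs $\Sigma_j=\{|y''-w_j|<\rho_j\}$ satisfy
\begin{equation}\label{eq:slab}
\int_{\Sigma_j}\zeta\,d\mu_j=(\Theta(x_0)+o(1))\,|B^m_{\rho_j}|,\qquad\int_{\Sigma_j\setminus G_j'}\zeta\,d\mu_j=o(\rho_j^m).
\end{equation}
By $(*)$, $\mu_j(B_{\rho_j}(x)\cap\Sigma_j)\geq c\rho_j^m$ for every $x\in G_j'\cap\Sigma_j$. The $2\rho_j$-separated subsets of $G_j'\cap\Sigma_j$ therefore have bounded cardinality.

Along a subsequence we thus find a fixed $R_0\geq3$ and points $x_j^1,\dots,x_j^J\in G_j'\cap\Sigma_j$ such that the balls $B_{R_0\rho_j}(x_j^i)$ are disjoint and cover $G_j'\cap\Sigma_j$. By $(*)$, the intersection of the $i$-th ball with $\Sigma_j$ has measure $(e_i+o(1))|B^m_{\rho_j}|$, with $e_i\in\En$. Now \eqref{eq:slab} gives $\Theta(x_0)=e_1+\dots+e_J$.
\end{proof}

\section{Proof of the min-max theorem}\label{sec:minmax}

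\subsection{Regularized energies}

In order to differentiate with respect to $p$, we need energies defined on a space that does not depend on $p$. Let $q=n-1/2$ and $p\in(n-1/4,n)$. For small $\eta>0$ and $u\in W^{1,q}(M;\R^\ell)$ we set
\[
f(z):=(\eta^2+z^2)^{p/2}(1+\eta^2z^2)^{(q-p)/2},\qquad e_\eta(u):=f(|\nabla u|)+\frac{W(u)}\eta,\qquad\F_{p,\eta}(u):=\int_Me_\eta(u).
\]
With $a(z):=f'(z)/z$, a direct computation gives
\begin{equation}\label{eq:f}
az^2\leq pf,\qquad f\leq C(az^2+1),\qquad-\frac23\leq\frac{za'}a\leq n,\qquad\partial_pf=\frac f2\log\frac{\eta^2+z^2}{1+\eta^2z^2}.
\end{equation}
In particular $|\partial_p^i\F_{p,\eta}|\leq|\log\eta|^i\F_{p,\eta}$ for $i=1,2$.

The functional $\F_{p,\eta}$ is $C^1$ and coercive. Its gradient term is strictly convex with $q$-growth, and its potential term is compact, so it satisfies the Palais--Smale condition. Its critical points solve
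\begin{equation}\label{eq:EL}
\dv\big(a(|\nabla u|)\nabla u\big)=\nabla W(u)/\eta.
\end{equation}
This is a nondegenerate system of Uhlenbeck type with bounded right-hand side. Its solutions are $C^{1,\alpha}$ by \cite{Tolksdorf}, and hence smooth. Thus $e_\eta(u)\vol$ and $S=a\,du^Tdu/e_\eta(u)$ form a stationary pair with exponent $p$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:epsreg}
There is $K$, independent of $p$ and $\eta$, such that every solution of \eqref{eq:EL} satisfies $|\nabla u|\leq K\eta^{-1/p}$. If moreover $\eta^{1/p}\leq r\leq1/K$ and $r^{p-d}\int_{B_r(x)}e_\eta(u)\leq1/K$, then
\[
|\nabla u|\leq K/r\ \text{ in }B_{r/2}(x),\qquad\int_{B_{r/4}(x)}a|\nabla^2u|^2\leq C(r).
\]
\end{lemma}

The following is a version of Wang's compactness theorem \cite{Wang}, to which we add the convergence of the derivative in $p$.

\begin{prop}\label{prop:limit}
Let $u_\eta$ be critical points of $\F_{p,\eta}$ with bounded energy, where $\eta\to0$. Then $\partial_p\F_{p,\eta}(u_\eta)$ is bounded, uniformly for $p$ in compact subsets of $(n-1/4,n)$. For fixed $p$, a subsequence converges in $W^{1,p}$ to a $2K$-regular stationary $p$-harmonic map $u\colon M\to N$, and
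\[
\F_{p,\eta}(u_\eta)\to\int_M|\nabla u|^p,\qquad\partial_p\F_{p,\eta}(u_\eta)\to\int_M|\nabla u|^p\log|\nabla u|.
\]
\end{prop}

\begin{proof}
For a stationary pair on $M$ put $\mathcal I(r)=\int\theta(x,r)\,d\mu(x)$. We claim that, for exponents in a compact subset of $(n-1,n)$, there is $\varrho\in(0,1)$ such that
\[
\mathcal I(\varrho^2r)\leq(1-\varrho)\mathcal I(r)\qquad\text{for all }r\leq\varrho.
\]
Otherwise, take counterexamples with $\varrho\to0$, and let $\Delta=\theta(\cdot,r)-\theta(\cdot,\varrho^2r)$. By \eqref{eq:avg}, each of them has a point $x\in\supp\mu$ with
\[
\Delta(x)+\fint_{B_{\varrho r}(x)}\Delta\,d\mu\leq C\varrho\,\theta(x,r).
\]
We rescale at $x$ by $\varrho r$ and divide by $\theta(x,r)$. The limit satisfies the assumptions of Lemma~\ref{lem:rigid} with a noninteger exponent, which is impossible.

For $\mu_\eta=e_\eta(u_\eta)\vol$, the claim gives $\mathcal I(r)\leq Cr^b$ for some $b>0$. By Lemma~\ref{lem:epsreg}, the inequality $|\nabla u_\eta(x)|>K/r$ implies $\theta(x,2r)\geq c$. Hence $\mu_\eta(\{|\nabla u_\eta|>\lambda\})\leq C\lambda^{-b}$. Since $\eta|\nabla u_\eta|\to0$ uniformly, it follows that $\nabla u_\eta$ is bounded in $L^{p+b/2}$. This proves the first assertion.

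Pass to a subsequence with $\mu_\eta\rightharpoonup\mu_*$ and $u_\eta\rightharpoonup u$. Let $\Sigma$ be the closed set where the density ratios of $\mu_*$ are at least a small fixed constant at all scales. It is Lebesgue-null, and it is $\mu_*$-null because $\mathcal I(r)\leq Cr^b$ also for $\mu_*$.

Near each point outside $\Sigma$, Lemma~\ref{lem:epsreg} applies. There $u_\eta\to u$ uniformly, and $\sqrt a\,\nabla u_\eta$ is bounded in $W^{1,2}$. So $\nabla u_\eta\to\nabla u$ a.e., along a subsequence. Close to $N$ we have $|\nabla W|^2=4W$ and $\nabla^2W\geq-C\dist(\cdot,N)$. Testing \eqref{eq:EL} with $\zeta\nabla W(u_\eta)$, for a cutoff $\zeta$, therefore gives
\[
\frac1\eta\int\zeta W(u_\eta)\leq C_\zeta\sup_{\supp\zeta}\dist(u_\eta,N)\to0.
\]
As $\mu_*(\Sigma)=0$, the potential energy tends to zero on all of $M$. The bound in $L^{p+b/2}$ now gives strong convergence in $W^{1,p}$ and the two stated limits.

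The identity \eqref{eq:stat} and the gradient bound of Lemma~\ref{lem:epsreg} pass to the limit. Finally, every tangent field on $N$ extends to a compactly supported field $Y$ on $\R^\ell$ with $Y\cdot\nabla W=0$. Testing \eqref{eq:EL} with $\zeta Y(u_\eta)$ and passing to the limit shows that $u$ is weakly $p$-harmonic.
\end{proof}

\subsection{Choice of the exponents}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:minmax}]
We only consider $p$ so close to $n$ that $c(p)$ is much larger than the energies of the maps $\Psi_0(\xi)$. Let $c_\eta(p)$ be the min-max value of $\F_{p,\eta}$ over the continuous extensions of $\Psi_0$ with values in $W^{1,q}$.

\emph{Step 1: $c_\eta(p)\to c(p)$ as $\eta\to0$.} From $f(z)\leq(\eta+z)^p$ we get $\limsup c_\eta(p)\leq c(p)$. For the converse, fix $\Lambda$ and a small $t>0$. Apply the heat semigroup $e^{t\Delta}$ to an almost optimal family for $c_\eta(p)$.

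The resulting maps are bounded in $C^1$ independently of $\eta$, so $z^p\leq(1+o(1))f(z)$ on the range of their gradients. We also have $|\nabla e^{t\Delta}u|\leq e^{Ct}e^{t\Delta}|\nabla u|$ and $\|e^{t\Delta}u-u\|_{L^1}\leq C\sqrt t\,\|\nabla u\|_{L^1}$. By Jensen's inequality,
\[
\int_M|\nabla e^{t\Delta}u|^p+\Lambda W(e^{t\Delta}u)\leq e^{Ct}c_\eta(p)+C_p\Lambda\sqrt t+o(1)\qquad\text{as }\eta\to0.
\]
We restore the boundary values by the homotopy $e^{t'\Delta}\Psi_0$, $0\leq t'\leq t$, whose energy stays below $c(p)/2$. Letting $t\to0$ and then $\Lambda\to\infty$ proves the claim.

Note also that $c_\eta(p_1)\leq c_\eta(p_2)+C$ for $p_1\leq p_2$, because $\partial_pf\geq0$ for $z\geq1$. So, on compact intervals and for small $\eta$, the values $c_\eta$ are uniformly bounded and lie above the boundary energies.

\emph{Step 2: critical points with a large derivative.} The function $c_\eta$ is locally Lipschitz. Let $p$ be a point of differentiability, and let $t_i\to0^+$. Choose families $\Psi_i$ with $\max\F_{p-t_i,\eta}\circ\Psi_i\leq c_\eta(p-t_i)+t_i^2$. They form a minimizing sequence for $c_\eta(p)$.

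Let $\mathcal S_i$ be the set of maps of $\Psi_i$ with $\F_{p,\eta}\geq c_\eta(p)-t_i^2$. For $u\in\mathcal S_i$,
\[
\partial_p\F_{p,\eta}(u)=\frac{\F_{p,\eta}(u)-\F_{p-t_i,\eta}(u)}{t_i}+O(t_i)\geq c_\eta'(p)-o(1).
\]
There is a Palais--Smale sequence at level $c_\eta(p)$ whose distance from $\mathcal S_i$ tends to zero. Otherwise the quantitative deformation lemma \cite[Lemma~2.3]{Willem} would push $\mathcal S_i$ below this level, without raising the energy elsewhere or moving the boundary values. Passing to the limit, we obtain a critical point $u_{p,\eta}$ with
\[
\F_{p,\eta}(u_{p,\eta})=c_\eta(p),\qquad\partial_p\F_{p,\eta}(u_{p,\eta})\geq c_\eta'(p).
\]

\emph{Step 3: conclusion.} Fix a sequence $\eta\to0$, and define for a.e.\ $p$
\[
G(p):=(n-p)\limsup_{\eta\to0}\,c_\eta'(p)/c_\eta(p).
\]
By Step 2 and Proposition~\ref{prop:limit}, the functions $c_\eta'/c_\eta$ are locally uniformly bounded from above. Fatou's lemma and \eqref{eq:growth} give
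\begin{equation}\label{eq:G}
\int_{p_1}^{p_2}G(p)\frac{dp}{n-p}\geq\log\frac{c(p_2)}{c(p_1)}\geq\int_{p_1}^{p_2}\frac{dp}{n-p}-C,
\end{equation}
with $C$ independent of $p_1<p_2<n$.

For a.e.\ $p$, we apply Proposition~\ref{prop:limit} along a subsequence that realizes the upper limit. We get a $2K$-regular stationary map $u_p$ with energy $c(p)$, and
\begin{equation}\label{eq:squeeze}
G(p)\leq\frac{n-p}{c(p)}\int_M|\nabla u_p|^p\log|\nabla u_p|\leq1+o(1)\qquad\text{as }p\to n^-.
\end{equation}
The last inequality is \eqref{eq:entropy}.

In the variable $-\log(n-p)$, the bounds \eqref{eq:G} and \eqref{eq:squeeze} show that the mean of $|G-1|$ over long initial intervals tends to zero. Hence $G\to1$ along a set $\mathcal P$ of logarithmic density one. By \eqref{eq:squeeze}, condition \eqref{eq:equality} holds along $\mathcal P$, and Theorem~\ref{thm:main}$(iii)$ applies. The limit is nonzero by \eqref{eq:growth}.
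\end{proof}

\subsection{Upper and lower bounds for the min-max values}

Let $\Pi$ be the nearest point projection onto $N$, defined on a neighborhood of width $2\delta_N$. We need the following lemma, which is also proved in the Appendix.

\begin{lemma}\label{lem:balls}
There is $\delta_1>0$ such that the following holds for $p\in(n-1/4,n)$ and $\Lambda\geq\Lambda(p)$. Let $w\colon\overline B{}^n\to\R^\ell$ be Lipschitz, with
\[
\int_{B^n}\big(|\nabla w|^p+\Lambda W(w)\big)+\int_{\partial B^n}\big(|\nabla_{\partial B^n}w|^p+\Lambda W(w)\big)\leq\frac{\delta_1}{n-p}.
\]
Then $\dist(w,N)<\delta_N/2$ on $\partial B^n$, and $\Pi\circ w|_{\partial B^n}$ is null-homotopic.
\end{lemma}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:minmax}]
\emph{Upper bound.} Take a smooth triangulation of $M$, and a piecewise affine map $F\colon M\to B^n_{1/4}$ of rank $n$ on each $d$-simplex. The measure $F_\#\vol$ has bounded density. Let $\tilde\alpha\colon\R^n\to\R^\ell$ be smooth and equal to $\alpha(y/|y|)$ for $|y|\geq1$. For $\varrho<1/4$ set
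\[
\Psi(\xi):=\tilde\alpha\big(\varrho^{-1}(\xi+\min\{1,2-2|\xi|\}F)\big).
\]
The energy of this family is at most $C\int_{B_1^n}|y|^{-p}dy+C\Lambda\varrho^n$. Letting $\varrho\to0$ gives $c(p)\leq C/(n-p)$.

\emph{Lower bound.} Suppose that $(n-p)c(p)<\delta_2$, and let $\Lambda=\Lambda(p)$. There is a family $\Psi$ with energies less than $\delta_2/(n-p)$. After smoothing, we may assume that it is continuous into $C^1$. Triangulate $\overline B{}^n$ so finely that $\Psi$ oscillates by less than $\delta_N/2$ in $C^0$ on each simplex, and in such a way that each simplex meets at most $C(n)$ others.

Fix a coordinate ball in $M$. To the vertices of the triangulation we assign independent, uniformly distributed points of this ball. We extend the assignment affinely on each simplex, obtaining a random map $X\colon\overline B{}^n\to M$. For every $\xi$, the law of $X(\xi)$ has density at most $C$, since one barycentric coordinate of $\xi$ is at least $1/(n+1)$.

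For each $n$-simplex $\Delta$ fix $\xi_\Delta\in\Delta$, and let $w_\Delta=\Psi(\xi_\Delta)\circ X|_\Delta$. Using barycentric coordinates and a fixed bi-Lipschitz map, we regard $w_\Delta$ as defined on $\overline B{}^n$. The expected value of the quantity in Lemma~\ref{lem:balls} is at most $C\delta_2/(n-p)$. So $w_\Delta$ violates the assumption of that lemma with probability at most $C\delta_2/\delta_1$. This event depends only on the vertices of $\Delta$.

The Lov\'asz local lemma \cite{EL} states that finitely many events can be avoided simultaneously if each has probability at most $1/(4k)$ and is independent of the collection of all the others except at most $k$. Thus, if $\delta_2$ is small enough, independently of $p$, we can choose $X$ so that Lemma~\ref{lem:balls} applies to every $w_\Delta$.

The map $\xi\mapsto\Pi\big(\Psi(\xi)(X(\xi))\big)$ is then defined on the $(n-1)$-skeleton, and it is null-homotopic on the boundary of each $n$-simplex. It equals $\alpha$ on $\Sp^{n-1}$. Hence $\alpha$ is null-homotopic, which is a contradiction.
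\end{proof}

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:epsreg}]
By the maximum principle, $|u|\leq C$. Write $z=|\nabla u|$ and $f=f(z)$. Differentiating \eqref{eq:EL} and multiplying by $\nabla u$ gives
\begin{equation}\label{eq:bochner}
\dv(\mathbf A\nabla f)\geq\tfrac13a|\nabla^2u|^2-Cf+\eta^{-1}\nabla^2W(u)[\nabla u,\nabla u],\qquad\mathbf A:=\mathrm{Id}+\frac{za'}a\,\frac{du^Tdu}{z^2}.
\end{equation}
By \eqref{eq:f}, $\mathbf A$ is uniformly elliptic. We use the De Giorgi--Moser estimate: if $\dv(\mathbf A\nabla f)\geq-b$ in $B_\rho(y)$ for a constant $b\geq0$, then the value of $f$ at $y$ is at most $C\fint_{B_\rho(y)}f+C\rho^2b$.

Let $\lambda=\max z$ be attained at $y$. Fix a large constant $A$. We may assume that $\lambda$ is large compared with $A$, and we set $\rho=A/\lambda$. Test \eqref{eq:EL} with $\zeta u$, where $\zeta$ is a cutoff in $B_{2\rho}(y)$. Since $f'(z)\leq pf(\lambda)/\lambda$, this gives $\fint_{B_\rho(y)}f\leq Cf(\lambda)/A+C/\eta$. By \eqref{eq:bochner},
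\[
f(\lambda)\leq C\big(A^{-1}+A^2\lambda^{-2}\big)f(\lambda)+CA^2/\eta.
\]
Hence $f(\lambda)\leq C/\eta$. This implies $\lambda\leq C\eta^{-1/p}$, and so $f\geq cz^p$ on $M$.

Now assume that the energy in $B_r(x)$ is small. By monotonicity, $\rho^{p-d}\int_{B_\rho(y)}e_\eta\leq C/K$ for all $y\in B_{3r/4}(x)$ and $\rho\leq r/4$. Take $\rho=c\eta^{1/p}$ and use the gradient bound just proved. For large $K$, we see that $u$ maps $B_{3r/4}(x)$ into the region where $W=\dist(\cdot,N)^2$.

In this region $\nabla^2W\geq-C|\nabla W|$, while $\eta^{-1}|\nabla W(u)|\leq Ca|\nabla^2u|$ by \eqref{eq:EL}. So \eqref{eq:bochner} gives
\begin{equation}\label{eq:bochner2}
\dv(\mathbf A\nabla f)\geq\tfrac16a|\nabla^2u|^2-C(1+z^2)f\qquad\text{in }B_{3r/4}(x).
\end{equation}

Suppose that $z>K/r$ somewhere in $B_{r/2}(x)$. Let $y$ maximize $z\cdot\dist(\cdot,\partial B_{3r/4}(x))$, and put $\lambda=z(y)$. Then $B_{1/\lambda}(y)\subset B_{3r/4}(x)$, and $z\leq2\lambda$ on this ball. The De Giorgi--Moser estimate on $B_{c/\lambda}(y)$ gives $f(\lambda)\leq C\lambda^p/K$, which is false for large $K$. The bound on $\int a|\nabla^2u|^2$ follows by integrating \eqref{eq:bochner2} against the square of a cutoff.
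\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:balls}]
Write $\ep=n-p$ and $\Lambda=\varrho^{-p}$, and assume that $\varrho^\ep\leq1/2$. Since $p>n-1$, the first assertion follows from Morrey's inequality when $\Lambda$ is large. Extend $w$ to $B_3$ by $w(x/|x|)$, and let $\omega$ be the measure $(|\nabla w|^p+\Lambda W(w))\,dx$ on $B_3$. Its mass is at most $C\delta_1/\ep$. The function
\[
\lambda(r):=\int_0^r\max\{t,\varrho\}^{\ep-1}dt
\]
is subadditive, and $\lambda(1)\geq1/(2\ep)$.

Let $\Sigma=\{\dist(w,N)\geq\delta_N\}$, a compact subset of $B_1$. For every $x\in\Sigma$ there is $r\leq\varrho$ with $\omega(B_r(x))\geq c\lambda(r)$. Otherwise $r^{-\ep}\omega(B_r(x))\leq c(r/\varrho)^{1-\ep}$ for all $r\leq\varrho$. The Poincar\'e inequality on dyadic balls would then give $\fint_{B_\varrho(x)}|w-w(x)|\leq Cc^{1/p}$, while $\fint_{B_\varrho(x)}W(w)\leq Cc$. This is impossible for small $c$.

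We apply Vitali's covering lemma to these balls. Then we repeatedly merge two intersecting balls into one that contains both and whose radius is the sum of their radii. By subadditivity, we obtain finitely many disjoint closed balls whose interiors cover $\Sigma$, each satisfying
\begin{equation}\label{eq:ball}
\omega(B)\geq c_1\lambda(\operatorname{radius}B).
\end{equation}

If $\Pi\circ w$ is not null-homotopic on the boundary of one of these balls, we expand this ball until it touches another one, and then we merge again. By Morrey's inequality, each sphere of radius $t$ swept out in this way carries energy at least $ct^{\ep-1}$. So \eqref{eq:ball} is preserved, provided $c_1$ is small.

For small $\delta_1$, \eqref{eq:ball} prevents any radius from reaching $1$, and thus all the balls stay in $B_3$. Each merging reduces the number of balls, so the process stops. At that stage $\Pi\circ w$ is null-homotopic on the boundary of every ball. Therefore $\Pi\circ w|_{\partial B_3}$ extends to a continuous map from $\overline B_3$ to $N$.
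\end{proof}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{1pt}

\bibitem{Allard72} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972).

\bibitem{Allard86} W.~K. Allard. An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled. \emph{Proc. Sympos. Pure Math.} 44 (1986).

\bibitem{Almgren} F.~J. Almgren. \emph{The theory of varifolds}. Mimeographed notes, Princeton, 1965.

\bibitem{AS} L.~Ambrosio and H.~M. Soner. A measure theoretic approach to higher codimension mean curvature flows. \emph{Ann. Scuola Norm. Sup. Pisa} 25 (1997).

\bibitem{Badran} M.~Badran. Nonabelian Higgs fields from minimal submanifolds. arXiv:2610.35837.

\bibitem{BBO} F.~Bethuel, H.~Brezis and G.~Orlandi. Asymptotics for the Ginzburg--Landau equation in arbitrary dimensions. \emph{J. Funct. Anal.} 186 (2001).

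\bibitem{CFW} G.~Canevari, H.~Fu and W.~Wang. Asymptotics of minimizers for Ginzburg--Landau-type functionals in high dimensions. arXiv:2605.04442.

\bibitem{CFP} M.~Caselli, M.~Freguglia and N.~Picenni. Coercivity and Gamma-convergence of the $p$-energy of sphere-valued Sobolev maps. arXiv:2503.14142.

\bibitem{CS} Y.~Chen and M.~Struwe. Existence and partial regularity results for the heat flow for harmonic maps. \emph{Math. Z.} 201 (1989).

\bibitem{DDG} G.~De~Philippis, A.~De~Rosa and F.~Ghiraldin. Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{EL} P.~Erd\H{o}s and L.~Lov\'asz. Problems and results on 3-chromatic hypergraphs and some related questions. In \emph{Infinite and finite sets}, North-Holland, 1975.

\bibitem{Guaraco} M.~A.~M. Guaraco. Min-max for phase transitions and the existence of embedded minimal hypersurfaces. \emph{J. Differential Geom.} 108 (2018).

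\bibitem{HLW} R.~Hardt, F.-H. Lin and C.~Wang. Singularities of $p$-energy minimizing maps. \emph{Comm. Pure Appl. Math.} 50 (1997).

\bibitem{HT} J.~Hutchinson and Y.~Tonegawa. Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory. \emph{Calc. Var.} 10 (2000).

\bibitem{Jerrard} R.~L. Jerrard. Lower bounds for generalized Ginzburg--Landau functionals. \emph{SIAM J. Math. Anal.} 30 (1999).

\bibitem{Lamm} T.~Lamm. Energy identity for approximations of harmonic maps from surfaces. \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{Lin} F.-H. Lin. Gradient estimates and blow-up analysis for stationary harmonic maps. \emph{Ann. of Math.} 149 (1999).

\bibitem{LR} F.-H. Lin and T.~Rivi\`ere. Energy quantization for harmonic maps. \emph{Duke Math. J.} 111 (2002).

\bibitem{NV} A.~Naber and D.~Valtorta. Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps. \emph{Ann. of Math.} 185 (2017).

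\bibitem{NVidentity} A.~Naber and D.~Valtorta. Energy identity for stationary harmonic maps. arXiv:2401.02242.

\bibitem{NVV} A.~Naber, D.~Valtorta and G.~Veronelli. Quantitative regularity for $p$-harmonic maps. \emph{Comm. Anal. Geom.} 27 (2019).

\bibitem{PPS} D.~Parise, A.~Pigati and D.~Stern. Nonabelian Yang--Mills--Higgs and Plateau's problem in codimension three. arXiv:2502.07756.

\bibitem{PSHiggs} A.~Pigati and D.~Stern. Minimal submanifolds from the abelian Higgs model. \emph{Invent. Math.} 223 (2021).

\bibitem{PSquant} A.~Pigati and D.~Stern. Quantization and non-quantization of energy for higher-dimensional Ginzburg--Landau vortices. \emph{Ars Inven. Anal.} (2023).

\bibitem{Preiss} D.~Preiss. Geometry of measures in $\R^n$: distribution, rectifiability, and densities. \emph{Ann. of Math.} 125 (1987).

\bibitem{SU} J.~Sacks and K.~Uhlenbeck. The existence of minimal immersions of 2-spheres. \emph{Ann. of Math.} 113 (1981).

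\bibitem{Sandier} E.~Sandier. Lower bounds for the energy of unit vector fields and applications. \emph{J. Funct. Anal.} 152 (1998).

\bibitem{Schoen} R.~Schoen. Analytic aspects of the harmonic map problem. In \emph{Seminar on nonlinear partial differential equations}, Springer, 1984.

\bibitem{SternCircle} D.~Stern. $p$-Harmonic maps to $S^1$ and stationary varifolds of codimension two. \emph{Calc. Var.} 59 (2020).

\bibitem{SternGL} D.~Stern. Existence and limiting behavior of min-max solutions of the Ginzburg--Landau equations on compact manifolds. \emph{J. Differential Geom.} 118 (2021).

\bibitem{SternPass} D.~Stern. Mountain pass energies between homotopy classes of maps. \emph{Adv. Math.} 378 (2021).

\bibitem{Struwe} M.~Struwe. The existence of surfaces of constant mean curvature with free boundaries. \emph{Acta Math.} 160 (1988).

\bibitem{Tolksdorf} P.~Tolksdorf. Everywhere-regularity for some quasilinear systems with a lack of ellipticity. \emph{Ann. Mat. Pura Appl.} 134 (1983).

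\bibitem{TW} T.~Toro and C.~Wang. Compactness properties of weakly $p$-harmonic maps into homogeneous spaces. \emph{Indiana Univ. Math. J.} 44 (1995).

\bibitem{Wang} C.~Wang. Limits of solutions to the generalized Ginzburg--Landau functional. \emph{Comm. Partial Differential Equations} 27 (2002).

\bibitem{Willem} M.~Willem. \emph{Minimax theorems}. Birkh\"auser, 1996.

\end{thebibliography}

\end{document}
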